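\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{rec}[thm]{Recollection}
\newtheorem{cnstr}[thm]{Construction}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{cnv}[thm]{Convention}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\BO}{\mathrm{BO}}
\newcommand{\BSO}{\mathrm{BSO}}
\newcommand{\MO}{\mathrm{MO}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\ud}{\underline{d}}
\newcommand{\tv}{\tilde v}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\fib}{fib}
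\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\col}{col}

\title{On the Sullivan conjecture for complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Sullivan conjecture in all but finitely many dimensions: for $n$ sufficiently large, two smooth complete intersections of complex dimension $n$ are diffeomorphic if and only if they have the same total degree, Pontryagin classes and Euler characteristic. We also prove it for every $n\ge 3$ when the total degree is not divisible by the fourth power of a prime.

The obstruction to a diffeomorphism lies in the twisted cohomotopy of $\CP^n$. At each prime $p$, an argument with Newton polygons shows that it is either controlled by the Segal conjecture or has Adams filtration at least about $n/(2p-2)$. We dispose of the second case with a vanishing curve of slope $1/(2p^2-2)$ for the cokernel of $J$, which holds uniformly with coefficients in connective spectra of finite type.
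\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\ud=(d_1,\dots,d_r)$ be a sequence of positive integers. A transverse intersection of hypersurfaces of these degrees in $\CP^{n+r}$ is a closed $2n$-manifold $X_n(\ud)$, and Thom observed that its diffeomorphism type depends only on $n$ and $\ud$. By the Lefschetz theorem, the hyperplane class $x\colon X_n(\ud)\to\CP^\infty$ is $n$-connected. The number $\int x^n$ is the \emph{total degree} $d=d_1\cdots d_r$, and the total Pontryagin class is
\begin{equation}\label{eq:pont}
(1+x^2)^{n+r+1}\prod_{i=1}^r(1+d_i^2x^2)^{-1}.
\end{equation}

The \emph{Sullivan data} of $X_n(\ud)$ consist of $d$, the integer coefficients of $x^{2a}$ in \eqref{eq:pont} for $2a\le n$, and the Euler characteristic. For $n\ge3$ these are diffeomorphism invariants, and different multidegrees can have the same Sullivan data \cite{LW}. The Sullivan conjecture asserts that they are a complete set of invariants (see \cite[\S1]{CN}). Our main result is the following.

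\begin{thm}\label{thm:main}
There is an integer $n_0$ such that, for all $n\ge n_0$, two complete intersections of complex dimension $n$ are diffeomorphic if and only if they have the same Sullivan data.
\end{thm}

\begin{rmk}
The only dimensions in which we know the conjecture to have been proved before are $n=3$, where it follows from work of Wall and Jupp \cite{Wall,Jupp}, and $n=4$, where it is due to Crowley and Nagy \cite{CN}. The classification up to homeomorphism was obtained for $n=4$ by Fang and Klaus \cite{FK}, and for $n=5,6,7$ by Fang and Wang \cite{FW}. In general dimensions, Kreck and Traving \cite[Theorem A]{Kreck}, \cite{Traving} proved the conjecture for highly divisible total degrees. They require
\[\ord_p(d)\ge \frac{2n+1}{2(p-1)}+1\]
for all primes with $p(p-1)\le n+1$. Theorem \ref{thm:main} has no hypothesis on the degree.
\end{rmk}

\begin{rmk}
We do not obtain a numerical value for $n_0$. At finitely many primes, our estimates involve a sublinear function supplied by the nilpotence theorem. Thus we do not settle the dimensions $5\le n<n_0$.
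\end{rmk}

Part of the argument works in every dimension. Call the multiset of positive integers among $\ord_p(d_1),\dots,\ord_p(d_r)$ the \emph{$p$-type} of $\ud$. It is a partition of $\ord_p(d)$.

\begin{thm}\label{thm:alln}
Let $n\ge3$, and suppose that $X_n(\ud)$ and $X_n(\ud')$ have the same Sullivan data. If $\ud$ and $\ud'$ have the same $p$-type for every prime with $p^2-p-1\le n$, then $X_n(\ud)$ and $X_n(\ud')$ are diffeomorphic. This hypothesis holds whenever $d$ is not divisible by the fourth power of a prime.
\end{thm}

Our proof of Theorem \ref{thm:main} follows the plan by which Stolz \cite{Stolz} and Burklund, Hahn and Senger \cite{BHS} studied highly connected manifolds. One bounds the Adams filtration of a geometric obstruction from below, and the Adams filtration of the cokernel of $J$ from above. Here the obstruction $\Delta$ lies in the $2n$-th homotopy group of a Thom spectrum over $\CP^n$. As Kreck and Traving saw, each factor of $p$ in $d$ raises its $\mathrm H\F_p$-Adams filtration.

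The new lower bound is arithmetic. We show in Proposition \ref{prop:arith} that, if the Sullivan data agree but the $p$-types do not, then
\[\ord_p(d)\ \ge\ \frac{n+1}{2(p-1)}-\log_p(n+2)-1.\]
This is about half of what Kreck and Traving need. To use it we require a vanishing curve of slope less than $1/(4p-4)$. Let $j$ denote the $p$-local connective image of $J$ spectrum (Construction \ref{cnstr:j}), and let $c$ be the fiber of the unit $\Ss_{(p)}\to j$.

\begin{thm}\label{thm:curve}
For each prime $p$ there is a function $g_p$ with the following property. Let $Y$ be a connective $p$-local spectrum of finite type and let $k\le m$. Then every class in $\pi_k(c\otimes Y)$ of $\mathrm H\F_p$-Adams filtration greater than $g_p(m)$ maps to zero in $\pi_kY$. Moreover:
\begin{enumerate}
\item for fixed $p$, we have $g_p(m)=\dfrac{m}{2p^2-2}+o(m)$;
\item for all odd $p$, we have $g_p(m)\le 26m/p^2+11$.
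\end{enumerate}
\end{thm}

\begin{rmk}
For $Y=\Ss$, bounds of this kind are due to Davis and Mahowald \cite{DM}, Gonz\'alez \cite{Gonzalez} and Burklund \cite[Appendix B]{BHS}. Burklund has also obtained the slope $1/(2p^2-2)$ for the sphere at odd primes; see \cite[\S1]{Inertia}. These results do not suffice here, for two reasons. Our complexes have $n+1$ cells, and bounds for the sphere deteriorate under repeated extensions. Also, at $p=2$ the slope in \cite{BHS} is exactly $1/4$.
\end{rmk}

\subsection*{An outline of the paper}\

\smallskip\noindent\textbf{Section \ref{sec:class}:} We define $\Delta$, and deduce from a theorem of Kreck that its vanishing gives a diffeomorphism. The description of complete intersections by fiberwise power maps is that of Crowley and Nagy \cite{CN}.

\smallskip\noindent\textbf{Sections \ref{sec:arith}--\ref{sec:equal}:} We prove the arithmetic lower bound. We then show that $\Delta$ vanishes at $p$ when the $p$-types agree. The idea of applying the Segal conjecture for the circle to this problem is also taken from \cite{CN}.

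\smallskip\noindent\textbf{Section \ref{sec:proof}:} We prove Theorems \ref{thm:main} and \ref{thm:alln}, assuming one statement from the last section.

\smallskip\noindent\textbf{Sections \ref{sec:syn}--\ref{sec:curve}:} We prove Theorem \ref{thm:curve} and that statement using synthetic spectra. We resolve the sphere by $j$, in the spirit of the $bo$-resolutions of \cite{DM,Gonzalez}. As in \cite[Appendix B]{BHS}, the nilpotence theorem limits the number of stages that matter.

\subsection*{Conventions}
We assume $n\ge3$. We write $\ord_p$ for the $p$-adic valuation, $\gamma$ for the hyperplane bundle, and $\col\colon\CP^n\to S^{2n}$ for the collapse to the top cell. The spectrum $\MO\langle k\rangle$ is the Thom spectrum of $\BO\langle k\rangle=\tau_{\ge k}\BO$. Adams filtration means $\mathrm H\F_p$-Adams filtration unless another theory is named.

\section{The classification of complete intersections}\label{sec:class}

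\begin{cnv}
In Sections \ref{sec:class}--\ref{sec:proof} we fix multidegrees $\ud$ and $\ud'$ with the same Sullivan data in dimension $n$. Appending $1$'s changes neither manifold, so we assume that both have length $r$. By \eqref{eq:pont},
\begin{equation}\label{eq:power}
\prod_i d_i=\prod_i d_i',\qquad \sum_i d_i^{2a}=\sum_i (d_i')^{2a}\quad\text{for }0\le 2a\le n.
\end{equation}
\end{cnv}

\begin{ntn}
Let $\omega$ be a complex virtual bundle of rank zero over a space $X$, and let $E$ be a spectrum. We write $E^0(X;\omega)=[X^{-\omega},E]$, and $\pi^0(X;\omega)$ when $E=\Ss$. Under products, the twists $\omega$ add. The \emph{degree} of a class in $\pi^0(X;\omega)$ is its restriction to a point.

Let $Y_\omega$ be the Thom spectrum of the rank zero bundle $\omega-T\CP^n+\mathbb C^n$ over $\CP^n$. It has one cell in each of the dimensions $0,2,\dots,2n$, and Atiyah duality gives
\[E^0(\CP^n;\omega)\cong\pi_{2n}(Y_\omega\otimes E).\]
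The classes of degree zero in $\pi^0(\CP^n;\omega)$ are exactly the torsion classes. Multiplication by a class of degree $a$ with twist $\omega'$ is induced by a map $Y_\omega\to Y_{\omega+\omega'}$, which is multiplication by $a$ on integral homology. In particular, it raises Adams filtration if $p\mid a$.
\end{ntn}

\begin{cnstr}
For a line bundle $\lambda$ over $X$, the fiberwise $a$-th power map $\lambda\to\lambda^a$ is proper. It defines a class $\phi_a(\lambda)\in\pi^0(X;\lambda^a-\lambda)$ of degree $a$, and
\begin{equation}\label{eq:factor}
\phi_{ab}(\lambda)=\phi_a(\lambda)\,\phi_b(\lambda^a).
\end{equation}
Over $\CP^\infty$, put
\[\zeta=\sum_i(\gamma^{d_i}-\gamma),\qquad \Phi=\prod_i\phi_{d_i}(\gamma)\in\pi^0(\CP^\infty;\zeta).\]
Define $\zeta'$ and $\Phi'$ from $\ud'$ in the same way, and let $\delta=\zeta-\zeta'$. We use the same names for the restrictions of $\Phi$ and $\Phi'$ to $\CP^n$.
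\end{cnstr}

\begin{lem}[cf.\ \cite{CN}]\label{lem:PT}
Under the Pontryagin--Thom isomorphism, $\Phi\in\pi_{2n}Y_\zeta$ is represented by a complete intersection $X_n(\ud)$, with a map to $\CP^n$ that pulls $\gamma$ back to the hyperplane bundle.
\end{lem}

\begin{proof}
Choose generic holomorphic sections $s_i$ of $\gamma^{d_i}$. The fiberwise map $(z_i)\mapsto(z_i^{d_i}-s_i)$ is properly homotopic to the product of the power maps, and is transverse to the zero section. The total space of $\gamma^{\oplus r}$ is $\CP^{n+r}\setminus\CP^{r-1}$. The equations $z_i^{d_i}=s_i(x_0,\dots,x_n)$ have no solution on $\CP^{r-1}$, so their zero set is a smooth complete intersection of multidegree $\ud$.
\end{proof}

\begin{rec}\label{rec:KO}
We use the following facts from \cite{Fujii}. The ring $\KO^0(\CP^\infty)$ is $\Z[[y]]$, where $y$ is the real class underlying $\gamma-1$, and $\widetilde{\KO}{}^{-1}(\CP^n)=0$. The group $\KO^0(\CP^n)$ is torsion-free unless $n\equiv1\pmod4$. In that case it is $\Z[y]/(2y^h,y^{h+1})$ with $h=(n+1)/2$, and $y^h=\col^*\epsilon$ for the generator $\epsilon$ of $\pi_{2n}\BO\cong\Z/2$.
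\end{rec}

\begin{cnstr}\label{cnstr:Delta}
By \eqref{eq:power}, the real virtual bundle $\delta|_{\CP^n}$ is torsion. We define a ring spectrum $R$ and a Thom class $U\in R^0(\CP^n;\delta)$ as follows.
\begin{itemize}
\item If $\delta|_{\CP^n}=0$, let $R=\Ss$, and let $U$ come from the stable linear trivialization. This trivialization is unique, since $\widetilde{\KO}{}^{-1}(\CP^n)=0$.
\item Otherwise $n\equiv1\pmod 4$ and $\delta|_{\CP^n}=\col^*\epsilon$. Let $R=\MO\langle 2n\rangle$, and let $U$ come from the resulting lift to $\BO\langle 2n\rangle$.
\end{itemize}
The \emph{obstruction class} is
\[\Delta=\Phi-U\Phi'\in R^0(\CP^n;\zeta).\]
\end{cnstr}

\begin{rmk}\label{rmk:R}
In the second case, $R/\Ss$ is $2n$-connective with $\pi_{2n}(R/\Ss)=\Z/2$. At an odd prime $p$ it is $(2n+2)$-connective, so that $R^0(\CP^n;\omega)_{(p)}=\pi^0(\CP^n;\omega)_{(p)}$. The class $U$ then comes from the unique nullhomotopy of $\delta\colon\CP^n\to\BSO_{(p)}$.
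\end{rmk}

\begin{prop}\label{prop:kreck}
If $\Delta=0$, then $X_n(\ud)$ and $X_n(\ud')$ are diffeomorphic.
\end{prop}

\begin{proof}
Map $B=\CP^\infty\times\BO\langle n+1\rangle$ to $\BO$ by the sum of $\zeta-(n+1)\gamma$ and the universal bundle. Kreck proved that two complete intersections of dimension $n\ge3$ with the same Sullivan data are diffeomorphic if their normal bundles admit $n$-connected lifts to $B$ that are $B$-bordant \cite[Proposition 10]{Kreck}.

The inclusion $\CP^n\to\CP^\infty$ and the ring map $R\to\MO\langle n+1\rangle$ send $\pi_{2n}(Y_\zeta\otimes R)$ to the $B$-bordism group. By Lemma \ref{lem:PT}, the images of $\Phi$ and $U\Phi'$ are represented by $X_n(\ud)$ and $X_n(\ud')$. In both cases the first component of the map to $B$ is the hyperplane class. Since $\BO\langle n+1\rangle$ is $n$-connected, both maps to $B$ are $n$-connected.
\end{proof}

The group containing $\Delta$ is finitely generated, so we may prove that $\Delta=0$ one prime at a time.

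\section{Power sums and valuations}\label{sec:arith}

\begin{prop}\label{prop:arith}
If $\ud$ and $\ud'$ have different $p$-types, then
\[\ord_p(d)\ge\frac{n+1}{2(p-1)}-\log_p(n+2)-1.\]
\end{prop}

The point is that \eqref{eq:power} continues to hold, to high $p$-adic precision, after the degrees prime to $p$ are discarded.

\begin{lem}\label{lem:sigma}
For $a\ge1$, let $\sigma_a=\sum_{p\mid d_i}d_i^{2a}-\sum_{p\mid d_i'}(d_i')^{2a}$. Then
\[\ord_p(\sigma_a)\ge\frac{n+1}{p-1}-\log_p(n+2)-2.\]
\end{lem}

\begin{proof}
Consider the Laurent polynomial
\[\mu(z)=\sum_i(z^{d_i}+z^{-d_i})-\sum_i(z^{d_i'}+z^{-d_i'}),\]
and let $D=z\,\frac{d}{dz}$. By \eqref{eq:power} and symmetry, $(D^b\mu)(1)=0$ for $0\le b\le n$. Hence $\mu$ is divisible by $(z-1)^{n+1}$ in $\Z[z^{\pm1}]$.

Let $\xi$ be a $p$-th root of unity, so that $\ord_p(\xi-1)\ge1/(p-1)$. The Taylor coefficient $\mu^{(b)}(\xi)/b!$ is integral, and has valuation at least $(n+1-b)/(p-1)$. Legendre's formula gives $\ord_p(b!)\ge b/(p-1)-\log_p(b+1)$. Therefore
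\[\ord_p\mu^{(b)}(\xi)\ge\frac{n+1}{p-1}-\log_p(n+2)\]
for $b\le n+1$. The same bound holds for $b>n+1$, because $(n+1)!$ divides $b!$.

The operator $D^{2a}$ is an integral linear combination of the operators $z^b(d/dz)^b$. So the bound also holds for
\[\sum_{\xi^p=1}(D^{2a}\mu)(\xi)=2p\,\sigma_a.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:arith}]
Write $\rho=\ord_p(d)$. Since the $p$-types differ, $\rho\ge1$. Suppose that the inequality fails. Then $\rho\le n$, and Lemma \ref{lem:sigma} gives
\[\ord_p(\sigma_a/a)\ge\frac{n+1}{p-1}-2\log_p(n+2)-2>2\rho\qquad\text{for }1\le a\le\rho.\]
The polynomials
\[F(z)=\prod_{p\mid d_i}(1-d_i^2z),\qquad F'(z)=\prod_{p\mid d_i'}\bigl(1-(d_i')^2z\bigr)\]
have degree at most $\rho$, and $F/F'=\exp(-\sum_a\sigma_az^a/a)$. Since $2\rho+1\ge3$, this exponential is congruent to $1$ modulo $(p^{2\rho+1},z^{\rho+1})$. Hence $F\equiv F'\pmod{p^{2\rho+1}}$.

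Both Newton polygons rise from height $0$ to height $2\rho$. They are therefore determined by the coefficients modulo $p^{2\rho+1}$, and so they coincide. Their slopes are twice the entries of the two $p$-types, which is a contradiction.
\end{proof}

\section{Multidegrees of the same \texorpdfstring{$p$}{p}-type}\label{sec:equal}

In this section all spaces and groups of coefficients are localized at $p$. Let $g=3$ if $p=2$, and let $g$ be a topological generator of $\Z_p^\times$ otherwise.

\begin{rec}\label{rec:GO}
There are splittings $\mathrm{G/O}\simeq\BSO\times\operatorname{Cok}J$ and $\mathrm{SG}\simeq \operatorname{Im}J\times\operatorname{Cok}J$. The inclusion $\alpha\colon\BSO\to\mathrm{G/O}$ of the first factor lifts $\psi^g-1\colon\BSO\to\BSO$ \cite[Chapter 5]{MM}. By the Segal conjecture for the circle \cite{Feshbach}, the reduced group $\widetilde\pi^0(\CP^\infty)$ vanishes. Thus every map from $\CP^\infty$ to $\mathrm{SG}$, and hence to $\operatorname{Cok}J$, is null. It follows that every map $\CP^\infty\to\mathrm{G/O}$ factors through $\alpha$.
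\end{rec}

\begin{prop}\label{prop:equal}
If $\ud$ and $\ud'$ have the same $p$-type, then $\Delta$ vanishes $p$-locally.
\end{prop}

\begin{proof}
After reordering, $d_i=p^{e_i}u_i$ and $d_i'=p^{e_i}u_i'$ with $u_i,u_i'$ prime to $p$. By \eqref{eq:factor} we have $\Phi=Pa$ and $\Phi'=Pa'$ over $\CP^\infty$, where
\[P=\prod_i\phi_{p^{e_i}}(\gamma),\qquad a=\prod_i\phi_{u_i}(\gamma^{p^{e_i}}),\qquad a'=\prod_i\phi_{u_i'}(\gamma^{p^{e_i}}).\]
The classes $a$ and $a'$ have the same degree, which is prime to $p$. So they are invertible, and $t=a/a'$ is a fiber homotopy trivialization of $\delta$ of degree one. It satisfies $\Phi=t\Phi'$.

The pair $(\delta,t)$ is classified by a map $f\colon\CP^\infty\to\mathrm{G/O}$. By Recollection \ref{rec:GO} we may write $f=\alpha\beta$, and then $(\psi^g-1)\beta=\delta$. The operation $\psi^g-1$ is rationally invertible on reduced $\KO$-theory, so $\beta|_{\CP^n}$ is torsion.

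Suppose first that $\beta|_{\CP^n}=0$. Then $f|_{\CP^n}$ is null, so $t|_{\CP^n}$ is induced by a nullhomotopy of $\delta\colon\CP^n\to\BSO$. If $p=2$, this shows that $R=\Ss$. The nullhomotopy is unique, so at any prime we have $t|_{\CP^n}=U$, and $\Delta=0$.

Otherwise $p=2$, $n\equiv1\pmod4$ and $\beta|_{\CP^n}=\col^*\epsilon$. We claim that $d$ is even. Put $h=(n+1)/2$, an odd number which is at least $3$. Then $\beta=by^h+\cdots$ with $b$ odd. So the coefficient of $y^h$ in $\delta$ is $(9^h-1)b$, which has valuation $3$. By the Chern character and \eqref{eq:power}, this coefficient also equals
\[\frac{2}{(2h)!}\Bigl(\sum_i(d_i^2-1)^h-\sum_i\bigl((d_i')^2-1\bigr)^h\Bigr).\]
If $d$ were odd, this would have valuation at least $1+3h-(2h-1)=h+2>3$. This proves the claim.

Since $\psi^3$ acts trivially on $\pi_{2n}\BO=\Z/2$, the class $\alpha_*\epsilon\in\pi_{2n}(\mathrm{G/O})$ maps to zero in $\pi_{2n}\BSO$. Hence $\delta|_{\CP^n}=0$ and $R=\Ss$. Moreover, $\alpha_*\epsilon$ lifts to a class $\kappa\in\pi_{2n}\mathrm{SG}$, and $2\kappa=0$ because $\pi_{2n}\mathrm{SO}=0$. As $f|_{\CP^n}$ is the image of $\col^*\kappa$, we have $t|_{\CP^n}=U(1+\col^*\kappa)$. A class of degree $d$ acts on classes from the top cell as multiplication by $d$. Therefore
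\[\Delta=U\Phi'\cdot\col^*\kappa=\col^*(d\kappa)=0.\qedhere\]
\end{proof}

\section{The proofs of Theorems \ref{thm:main} and \ref{thm:alln}}\label{sec:proof}

The next statement is proved in Section \ref{sec:curve}, together with Theorem \ref{thm:curve}. The function $g_p$ is the same in both.

\begin{thm}\label{thm:kill}
Let $x\in\pi^0(\CP^n;\omega)_{(p)}\cong\pi_{2n}(Y_\omega)_{(p)}$ have degree zero and Adams filtration greater than $g_p(2n)$. If $p$ is odd, then $x=0$. If $p=2$, then $\phi_2(\gamma)x=0$.
\end{thm}

\begin{prop}\label{prop:large}
If $\ord_p(d)>g_p(2n)+2$, then $\Delta$ vanishes $p$-locally.
\end{prop}

\begin{proof}
Let $\rho=\ord_p(d)$. By \eqref{eq:factor}, each of $\Phi$ and $\Phi'$ is a product in which $\rho$ of the factors have degree $p$, and one of these is $\phi_p(\gamma)$. For odd $p$, Remark \ref{rmk:R} shows that $\Delta$ lies in $\pi^0(\CP^n;\zeta)_{(p)}$. It has degree zero and Adams filtration at least $\rho$, so Theorem \ref{thm:kill} applies.

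For $p=2$, write $\Phi=\phi_2(\gamma)a$ and $\Phi'=\phi_2(\gamma)\,b\,a'$, where $b$ is another factor of degree $2$. Both $a$ and $a'$ have Adams filtration at least $\rho-2$.

The class $Ub$ is the image of a cohomotopy class $u$. This is clear if $R=\Ss$. Otherwise the obstruction to lifting $U$ lies in $\pi_{2n}(Y_\delta\otimes R/\Ss)\cong\Z/2$, a group carried by the bottom cell of $Y_\delta$, and multiplication by $b$ kills it.

Thus $\Delta$ is the image of $\phi_2(\gamma)(a-ua')$. The class $a-ua'$ has degree zero and Adams filtration at least $\rho-2$, so Theorem \ref{thm:kill} applies again.
\end{proof}

\begin{lem}\label{lem:bigprime}
If $p^2-p-1>n$, then $\Delta$ vanishes $p$-locally.
\end{lem}

\begin{proof}
The prime $p$ is odd, and $\pi_{2i}\Ss_{(p)}=0$ for $0<i<p^2-p-1$ \cite[Theorem 4.4.20]{Ravenel}. So the degree is injective on $\pi^0(\CP^n;\zeta)_{(p)}$.
\end{proof}

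\begin{proof}[Proof of Theorem \ref{thm:main}]
Sullivan data are diffeomorphism invariants, so only the converse needs proof. By Propositions \ref{prop:kreck}, \ref{prop:arith}, \ref{prop:equal} and \ref{prop:large}, and Lemma \ref{lem:bigprime}, it suffices to show that, for large $n$,
\begin{equation}\label{eq:final}
\frac{n+1}{2(p-1)}-\log_p(n+2)-3>g_p(2n)
\end{equation}
for every prime with $p^2-p-1\le n$.

For each of the finitely many primes $p<208$, Theorem \ref{thm:curve}(1) gives $g_p(2n)=n/(p^2-1)+o(n)$. Since $p^2-1>2(p-1)$, the inequality \eqref{eq:final} holds for large $n$.

For $p\ge208$, Theorem \ref{thm:curve}(2) gives $g_p(2n)\le n/(4p)+11$. It is then enough that $n/(4p)>\log_2(n+2)+14$. As $p\le2\sqrt n$, this holds for all such $p$ once $n$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:alln}]
The first assertion follows from Propositions \ref{prop:kreck} and \ref{prop:equal} and Lemma \ref{lem:bigprime}.

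For the second, let $p^2-p-1\le n$, and let $K$ and $K'$ be the numbers of parts in the two $p$-types. If $p$ is odd, then \eqref{eq:power} with $2a=p-1$ gives $K\equiv K'\pmod p$. If $p=2$, then \eqref{eq:power} with $a=1$ gives $K\equiv K'\pmod4$. When $1\le\ord_p(d)\le3$, both numbers lie in $\{1,2,3\}$, so they are equal. A partition of an integer that is at most $3$ is determined by its number of parts.
\end{proof}

\section{Localizing synthetic spectra}\label{sec:syn}

\begin{cnv}
From now on spectra are $p$-local, and $q=2p-2$. We write $\ell$ for the connective Adams summand, so that $\ell=ku$ when $p=2$. We work in Pstr\k{a}gowski's category of $\mathrm H\F_p$-synthetic spectra \cite{Pst}, with unit $\one$, and grade by stem and Adams filtration. Thus our $\Ss^{k,s}$ is the $\Ss^{k,k+s}$ of \cite{BHS}, the categorical suspension is $\Sigma^{1,-1}$, and $\tau\in\pi_{0,-1}\one$.
\end{cnv}

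\begin{rec}\label{rec:syn}
We use the following facts; see \cite{Pst} and \cite[\S9]{BHS}.
\begin{enumerate}
\item The spheres $\Ss^{k,s}$ generate the category. The functor $\nu$ from spectra is symmetric monoidal, and $\tau^{-1}\nu X\simeq X$. It preserves filtered colimits, and those cofiber sequences which are short exact on mod $p$ homology.
\item A class in $\pi_kX$ of Adams filtration at least $s$ lifts to $\pi_{k,s}\nu X$.
\item Suppose that $X$ is connective of finite type, and that its Adams spectral sequence collapses at $E_2$. Then $\pi_{k,s}\nu X$ is the subgroup of $\pi_kX$ of filtration at least $s$.
\end{enumerate}
Statement (3) is usually given for $p$-complete $X$. The $p$-local version follows, because $\tau$ acts invertibly on $\nu$ of the rational spectrum $X^\wedge_p/X$.

In particular, with $\tv_i$ in bidegree $(2p^i-2,1)$,
\[\pi_{*,*}\nu\BP=\Z_{(p)}[\tau,\tv_0,\tv_1,\dots]/(\tau\tv_0-p),\qquad
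\pi_{*,*}\nu\ell=\Z_{(p)}[\tau,\tv_0,\tv_1]/(\tau\tv_0-p).\]
We choose the generators $v_i$ for $i\ge2$ in the kernel of $\BP_*\to\ell_*$.
\end{rec}

\begin{dfn}
A synthetic spectrum has \emph{weight $\le w$} if it is built by colimits and extensions from the spheres $\Ss^{k,s}$ with $k\ge0$ and $s\le w$.
\end{dfn}

Weights add under tensor products. If $Y$ is connective of finite type, a minimal cell structure shows that $\nu Y$ has weight $\le0$. Let $X$ have weight $\le w$. Induction over the cells of $X$ proves the following two statements.
\begin{itemize}
\item If $\sigma\ge0$ and $\pi_{k,s}M=0$ for $s>\sigma k+b$, then $\pi_{k,s}(M\otimes X)=0$ for $s>\sigma k+b+w$.
\item If $M$ has no homotopy in stems below $k_0$, then neither does $M\otimes X$.
\end{itemize}

\begin{cnstr}
Let $E$ be $\nu\ell$ or $\nu\BP$. Both are at least $\mathbb E_4$-rings \cite{BR,BM}. Define
\[LE=E[\tv_0^{-1}]\times_{E[(\tv_0\tv_1)^{-1}]}E[\tv_1^{-1}],\qquad \Gamma E=\fib(E\to LE).\]
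\end{cnstr}

\begin{lem}\label{lem:Gamma}
Let $X$ have weight $\le w$.
\begin{enumerate}
\item For $s>w$, the map $\pi_{k,s}(\nu\ell\otimes X)\to\pi_{k,s}(L\nu\ell\otimes X)$ is an isomorphism.
\item For $s>\frac{k}{2p^2-2}+w+1$, the map $\pi_{k,s}(\nu\BP\otimes X)\to\pi_{k,s}(L\nu\BP\otimes X)$ is injective.
\item For even $k$ and all $s$, the map $\pi_{k,s}\nu\ell\to\pi_{k,s}L\nu\ell$ is an isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
The sequence $\tv_0,\tv_1$ is regular on $\pi_{*,*}E$, so
\[\pi_{*,*}\Gamma E\cong\Sigma^{-2,2}\,\pi_{*,*}E/(\tv_0^\infty,\tv_1^\infty).\]
This is filtered by copies of $\pi_{*,*}E/(\tv_0,\tv_1)$ on generators in bidegrees $(-2-bq,\,2-a-b)$, for $a,b\ge1$.

For $E=\nu\ell$ the quotient ring is $\F_p[\tau]$. So $\pi_{k,s}\Gamma E=0$ for $s>0$, which gives (1). For $E=\nu\BP$ the quotient ring is $\F_p[\tau,\tv_2,\tv_3,\dots]$. So $\pi_{k,s}\Gamma E=0$ for $s>k/(2p^2-2)+1$, which gives (2). Finally, $\pi_{*,*}\Gamma E$ lies in even stems and maps to zero in $\pi_{*,*}E$, which gives (3).
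\end{proof}

\begin{cnstr}\label{cnstr:j}
For odd $p$, let $A=\ell$ and $e=q$. For $p=2$, let $A=ko$ and $e=4$. Put $A'=\tau_{\ge e}A$, and let $\theta\colon A\to A'$ be the usual lift of $\psi^g-1$. Its fiber is $j$, and the unit $\Ss\to j$ is a $K(1)$-equivalence and a rational equivalence (see \cite{Bousfield}). Write $\bar\theta\colon A/\Ss\to A'$ for the induced map. Define
\[J=\fib(\nu\theta\colon\nu A\to\nu A'),\qquad C=\fib(\one\to J)\simeq\Sigma^{-2,2}\cof(\nu\bar\theta).\]
The last description shows that $C$ has weight $\le2$.
\end{cnstr}

\begin{rec}\label{rec:split}
Let $\ell^{\langle a\rangle}$ be the $a$-th Adams cover of $\ell$, the $\ell$-module with homotopy $(p,v_1)^a$. The splittings of Mahowald and Milgram at $p=2$ \cite{Mahowald,Milgram}, and of Kane and Lellmann at odd primes \cite{Kane,Lellmann}, give equivalences of $\ell$-modules
\[\ell\otimes A/\Ss\simeq\bigoplus_{k\ge1}\Sigma^{ek}\ell^{\langle a_k\rangle}\oplus HV,\qquad
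\ell\otimes A'\simeq\bigoplus_{k\ge1}\Sigma^{ek}\ell^{\langle a_k'\rangle}\oplus HV'.\]
Here $HV$ and $HV'$ are sums of shifts of $\mathrm H\F_p$. For odd $p$ we have $a_k=\ord_p(k!)$ and $a_k'=\ord_p((k-1)!)$. For $p=2$, add $k$ to each of these numbers. In either case $a_k$ is nondecreasing, and $a_k-a_k'=\ord_p(k)$.

At $p=2$ we also have $A'\simeq ko\otimes\Sigma^4B_1$ for a complex $B_1$ with cells in dimensions $0,2,3$, and $ku\otimes B_1\simeq ku^{\langle1\rangle}$.
\end{rec}

We need two properties of $C$. The first says that its $\ell$-homology is $\tau$-power torsion after localization, and that large torsion orders occur only in high stems.

\begin{prop}\label{prop:Cprime}
There is an equivalence $L\nu\ell\otimes C\simeq L\nu\ell\otimes C'$, where
\[C'=\bigoplus_{k\ge1,\ p\mid k}\Sigma^{ek-2,\,2-a_k'}\,\one/\tau^{\ord_p(k)}.\]
\end{prop}

\begin{proof}
The functor $L\nu\ell\otimes_{\nu\ell}(-)$ kills $\nu\mathrm H\F_p$. The Adams tower of $\ell$ therefore shows that it sends $\nu\ell^{\langle a\rangle}$ to $\Sigma^{0,-a}L\nu\ell$. By Recollection \ref{rec:split}, the modules $L\nu\ell\otimes\nu(A/\Ss)$ and $L\nu\ell\otimes\nu A'$ are free. They have bases $\varepsilon_k$ and $\varepsilon_k'$, in bidegrees $(ek,-a_k)$ and $(ek,-a_k')$.

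Write $\bar\theta(\varepsilon_k)=\sum_ic_{ik}\varepsilon_i'$. By Lemma \ref{lem:Gamma}(3),
\[c_{ik}\in\pi_{e(k-i),\,a_i'-a_k}\nu\ell.\]
This group vanishes for $i>k$. For $i\le k$ we have $a_i'-a_k=(a_i-a_k)-\ord_p(i)$, with $a_i-a_k\le0$. Multiplication by $\tau$ is bijective on $\pi_{*,s}\nu\ell$ for $s\le0$. Hence $c_{ik}=\tau^{\ord_p(i)}m_{ik}$ for a unique $m_{ik}\in\pi_{e(k-i),\,a_i-a_k}\nu\ell$.

After inverting $\tau$ and $v_1$ and reducing modulo $p$, the triangular matrix $(m_{ik})$ represents $K(1)_*\bar\theta$, which is an isomorphism. So the diagonal entries $m_{kk}\in\Z_{(p)}$ are units, and $(m_{ik})$ defines an automorphism of the source. Up to this automorphism, $\bar\theta$ is the diagonal map $\varepsilon_k\mapsto\tau^{\ord_p(k)}\varepsilon_k'$. Taking its cofiber gives the result.
\end{proof}

The second property allows us to trade two factors of $C$ for one stage of the Adams--Novikov tower.

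\begin{prop}\label{prop:BP}
For every synthetic spectrum $X$, the map
\[\pi_{*,*}(L\nu\BP\otimes C^{\otimes2}\otimes X)\to\pi_{*,*}(L\nu\BP\otimes X)\]
is zero.
\end{prop}

\begin{proof}
Let $\mathcal B=\pi_{*,*}\nu\BP$. Recollection \ref{rec:syn}(3) identifies $\pi_{*,*}(\nu\BP\otimes\nu\ell)$ with
\[\mathcal B'=\mathcal B[t_1,t_2,\dots]/(\eta_R\tv_2,\eta_R\tv_3,\dots).\]
We claim that $\mathcal B\to\mathcal B'$ is faithfully flat after inverting either $\tv_0$ or $\tv_1$.

Let $\mathcal B'_k=\mathcal B[t_1,\dots,t_k]/(\eta_R\tv_2,\dots,\eta_R\tv_k)$. We compute its fibers over $\mathcal B$ from the congruence
\[\eta_Rv_i\equiv\sum_{a=0}^i v_a\,t_{i-a}^{p^a}\pmod{(p,v_1,v_2,\dots)^2},\]
in which $v_0=p$ and $t_0=1$ \cite[\S4.3]{Ravenel}.
\begin{itemize}
\item At a point where $\tv_0\ne0$, the equation $\eta_R\tv_i=0$ is linear in $t_i$ and determines it. The fiber is an affine line.
\item Consider a point where $\tv_0=0$ and $\tv_1\ne0$. For degree reasons, the coefficients of $t_{i+1}$ and of $t_i^{p+1}$ in $\eta_R\tv_{i+1}$ are multiples of $\tv_0$, and no higher power of $t_i$ occurs. So $\eta_R\tv_{i+1}$ is a polynomial in $t_1,\dots,t_i$, of degree $p$ in $t_i$, with leading coefficient $\tv_1$. The fiber is finite and free over the affine line with coordinate $t_k$.
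\end{itemize}
Thus, over either open set, $\mathcal B_k'$ is cut out by $k-1$ equations in $k$ variables and has nonempty fibers of dimension one. It is a relative global complete intersection, so it is flat \cite[Tag 00SW]{Stacks}, and hence faithfully flat. Passing to the colimit proves the claim.

Now let $M$ be a $\nu\BP$-module on which $\tv_0$ or $\tv_1$ acts invertibly. By the claim,
\[\pi_{*,*}M\to\pi_{*,*}(M\otimes\nu\ell)\cong\pi_{*,*}M\otimes_{\mathcal B}\mathcal B'\]
is injective. The composite $C\to\one\to\nu\ell$ is null, because the unit of $\nu\ell$ factors through $J$. So $\pi_{*,*}(M\otimes C)\to\pi_{*,*}M$ is zero.

For any $Z$, the object $L\nu\BP\otimes Z$ is naturally the fiber of a map between finite sums of such modules $M$. By the long exact sequence, a composite of two maps induced by $C\to\one$ is zero on its homotopy groups.
\end{proof}

\section{A uniform vanishing curve}\label{sec:curve}

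\begin{rec}\label{rec:nilp}
Let $N(m)$ be the least $N$ with the following property: for every connective spectrum $Y$ and every $k\le m$, all classes in $\pi_kY$ of $\BP$-Adams filtration at least $N$ vanish. The nilpotence theorem \cite{DHS} implies that $N(m)=o(m)$ \cite[Theorem 3.30]{Mathew}. For odd $p$, the vanishing line on the Adams--Novikov $E_2$-page gives
\[N(m)\le\frac{m}{p^2-p-1}+2;\]
see \cite[\S12 and Appendix B]{BHS}.
\end{rec}

\begin{dfn}
Fix $m$ and put $N=N(m)$. For $i\ge1$, let $t(i)$ be the number of integers $t\ge1$ with $i(ep^t-2)\le m$. Define
\[\Lambda=12\sum_{i=1}^{2N-1}t(i),\qquad g_p(m)=\frac{m}{2p^2-2}+4N+3+\Lambda.\]
\end{dfn}

\begin{lem}\label{lem:size}
The function $g_p$ satisfies (1) and (2) of Theorem \ref{thm:curve}.
\end{lem}

\begin{proof}
Exchanging the order of summation gives
\[\Lambda\le12\sum_{t\ge1}\min\Bigl(2N,\ \frac{m}{ep^t-2}\Bigr).\]
Since $N=o(m)$, dominated convergence gives $\Lambda=o(m)$. This proves (1).

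For odd $p$ we have $ep^t-2\ge p^{t+1}$, so $\Lambda\le18m/p^2$. We also have $\frac1{2p^2-2}+\frac4{p^2-p-1}\le\frac8{p^2}$. Together with Recollection \ref{rec:nilp}, this proves (2).
\end{proof}

\begin{lem}\label{lem:layer}
Let $X$ have weight $\le0$, and let $i\ge1$ and $k\le m$. If $s-12t(i)>2i+3$, then $\tau^{12t(i)}$ annihilates $\pi_{k,s}(J\otimes C^{\otimes i}\otimes X)$.
\end{lem}

\begin{proof}
Write $t=t(i)$. We first show that $\tau^{2t}$ annihilates $\pi_{k,s}(\nu\ell\otimes C^{\otimes i}\otimes Z)$ whenever $Z$ has weight $\le3$ and $s-2t>2i+3$.

Both $C$ and $C'$ have weight $\le2$. Proposition \ref{prop:Cprime}, applied to one factor at a time, gives $L\nu\ell\otimes C^{\otimes i}\simeq L\nu\ell\otimes(C')^{\otimes i}$. By Lemma \ref{lem:Gamma}(1), we may therefore replace $C$ by $C'$ in filtrations greater than $2i+3$.

The summand of $\nu\ell\otimes(C')^{\otimes i}\otimes Z$ indexed by $(k_1,\dots,k_i)$ has no homotopy in stems below $\sum_a(ek_a-2)$. If it contributes to the stem $k\le m$, then $i(ek_a-2)\le m$ for some $a$. For this $a$ we have $v=\ord_p(k_a)\le t$. The summand has $\one/\tau^v$ as a tensor factor, so $\tau^{2v}$ acts on it by zero. This proves the first assertion.

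It remains to see that $J$ is a retract of an iterated extension of at most six objects $\nu\ell\otimes Z$, each with $Z$ of weight $\le3$. For odd $p$, it is an extension of $\nu\ell$ and $\nu\ell\otimes\Ss^{q-1,1}$.

For $p=2$, let $\tilde\eta\in\pi_{1,1}\one$ be the lift of $\eta$ with cofiber $\nu(\Ss/\eta)$. Since $\pi_{3,3}\nu ko=0$, the object $\nu ko$ is a retract of $\nu ko\otimes\one/\tilde\eta^3$. The latter is an iterated extension of $\Sigma^{a,a}\nu ku$ for $a=0,1,2$. Finally, $J$ is an extension of $\nu ko$ and $\Sigma^{-1,1}\nu ko\otimes\nu(\Sigma^4B_1)$.
\end{proof}

\begin{thm}\label{thm:syn}
Let $Y$ be a connective spectrum of finite type, and let $k\le m$ and $s>g_p(m)$. Then every $x\in\pi_{k,s}(C\otimes\nu Y)$ has zero image in $\pi_kY$.
\end{thm}

\begin{proof}
We first climb the tower of powers of $C$, using the cofiber sequences
\[C^{\otimes i+1}\otimes\nu Y\to C^{\otimes i}\otimes\nu Y\to J\otimes C^{\otimes i}\otimes\nu Y.\]
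Apply Lemma \ref{lem:layer} for $i=1,\dots,2N-1$ in turn. Its hypothesis holds at each stage, because $s-\Lambda>4N+3$. We find that $\tau^\Lambda x$ lifts to
\[x_0\in\pi_{k,s-\Lambda}(C^{\otimes2N}\otimes\nu Y).\]

Let $I=\fib(\one\to\nu\BP)\simeq\Sigma^{-1,1}\nu(\BP/\Ss)$, which has weight $\le1$. We construct classes
\[x_i\in\pi_{k,s-\Lambda}(C^{\otimes2(N-i)}\otimes I^{\otimes i}\otimes\nu Y),\qquad 0\le i\le N,\]
all with the same image in $\pi_{k,s-\Lambda}\nu Y$.

Suppose given $x_i$ with $i<N$. Put $X=C^{\otimes2(N-i-1)}\otimes I^{\otimes i}\otimes\nu Y$, which has weight $\le4N$. Let $z$ be the image of $x_i$ under $C^{\otimes2}\otimes X\to X$. By Proposition \ref{prop:BP}, the class $z$ maps to zero in $L\nu\BP\otimes X$. Since
\[s-\Lambda>\frac{m}{2p^2-2}+4N+1,\]
Lemma \ref{lem:Gamma}(2) shows that it already maps to zero in $\nu\BP\otimes X$. So $z$ lifts to a class $x_{i+1}$ in the homotopy of $I\otimes X$.

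Now invert $\tau$. The class $x_N$ shows that the image of $x$ in $\pi_kY$ has $\BP$-Adams filtration at least $N$. It is therefore zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curve}]
The comparison maps from $\nu$ of a fiber to the fiber of $\nu$ give a map $\nu c\to C$ over $\one$. A class in $\pi_k(c\otimes Y)$ of Adams filtration at least $s$ lifts to $\pi_{k,s}(\nu c\otimes\nu Y)$, and so gives a class in $\pi_{k,s}(C\otimes\nu Y)$. Apply Theorem \ref{thm:syn} and Lemma \ref{lem:size}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kill}]
Let $Y=Y_\omega$, and lift $x$ to $\tilde x\in\pi_{2n,s}\nu Y$ with $s>g_p(2n)$. Let $\bar x$ be the image of $\tilde x$ in $\pi_{2n,s}(J\otimes\nu Y)$. If $\bar x=0$, then $\tilde x$ lifts to $C\otimes\nu Y$, and Theorem \ref{thm:syn} gives $x=0$.

Call a finite complex $Z$ with even cells \emph{good} if, for every $s$, the map
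\[\pi_{2n,s}(J\otimes\nu Z)\to\pi_{2n}(j\otimes Z)\otimes\Q\cong H_{2n}(Z;\Q)\]
is injective. Suppose that a subcomplex $Z'\subset Z$ and the quotient $Z/Z'$ are good. Then so is $Z$, because $\nu$ preserves this cofiber sequence and $H_{2n}(Z';\Q)$ injects into $H_{2n}(Z;\Q)$.

A complex $Z$ is also good if $\pi_{2n+1,*}\nu(A'\otimes Z)=0$ and each $\pi_{2n,s}\nu(A\otimes Z)$ injects into $\pi_{2n}(A\otimes Z)\otimes\Q$. By Recollections \ref{rec:syn}(3) and \ref{rec:split}, this applies to all even spheres when $p$ is odd. When $p=2$, it applies to $\Ss^{2n}$ and to the complexes $\Sigma^{2i}\Ss/\eta$.

For odd $p$ it follows that $Y$ is good. Since $x$ is torsion, $\bar x=0$, and we are done.

Let $p=2$. If $u$ is the Thom class of $Y$ and $\xi$ generates $H^2(\CP^n;\F_2)$, then $\mathrm{Sq}^2(u\xi^i)=(i+w)u\xi^{i+1}$ for some constant $w$. So the cells of $Y$ are paired into complexes $\Sigma^{2i}\Ss/\eta$, except possibly for the bottom cell $\Ss^0$ and the top cell $\Ss^{2n}$. Hence either $Y$ or $Y/\Ss^0$ is good. In both cases $\bar x$ comes from $\pi_{2n,s}J$ by way of the bottom cell.

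Consider the exact sequence
\[\pi_{2n+1,s-1}\nu A'\to\pi_{2n,s}J\to\ker\bigl(\theta\colon\pi_{2n,s}\nu ko\to\pi_{2n,s}\nu A'\bigr).\]
Each outer group has order at most $2$. The left one vanishes unless $2n\equiv0\pmod8$, and the right one vanishes unless $2n\equiv2\pmod8$. So $2$ annihilates $\pi_{2n,s}J$.

Multiplication by $\phi_2(\gamma)$ is induced by a map $Y\to Y'=Y_{\omega+\gamma^2-\gamma}$ of degree $2$ on the bottom cell. It therefore carries $\bar x$ to zero. The image of $\tilde x$ in $\nu Y'$ thus lifts to $C\otimes\nu Y'$, and Theorem \ref{thm:syn} gives $\phi_2(\gamma)x=0$.
\end{proof}

\end{document}
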